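\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conorm}{conorm}

\begin{document}
\title{Typical dissipative chaotic maps are determined by their statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of recovering a smooth map from its physical measure. For expanding maps this is impossible. We show that for $C^\infty$ diffeomorphisms $T$ of a closed manifold, outside a set of infinite codimension, every dissipative SRB measure $\mu$ is rigid: a smooth map that preserves $\mu$ agrees almost everywhere, to infinite order, with iterates of $T$. The dimension is arbitrary and zero Lyapunov exponents are allowed. The recovery of $T$ from $\mu$ satisfies a H\"older estimate in the Wasserstein distance, off a set of small measure. A connected expanding attractor determines $T$ up to iteration even as a set. As a consequence, every perturbation that does not vanish on the attractor changes the statistics at first order, and a prescribed linear response is produced by at most one perturbation on the attractor.
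\end{abstract}

\maketitle

\section{Introduction}

An expanding circle map $T$ cannot be recovered from its invariant density. Each density is shared by an infinite-dimensional family of maps, and the operator that sends a perturbation $\dot T$ to its linear response has an infinite-dimensional kernel. A prescribed change in the statistics can therefore be produced in many ways, and one looks for the cheapest \cite{GP,Kl}. In the same setting, Froyland and Galatolo \cite{FG} find the perturbation that maximises the response of an observable or of an eigenvalue. Optimal responses for hyperbolic systems are studied in \cite{FP,GN}.

Many of the systems one would like to control are invertible and contract volume, and their statistics are described by a singular SRB measure $\mu$. Which changes of such a system leave its statistics unchanged? The question also arises in system identification, where the failure of an invariant measure to determine the dynamics is a basic obstacle \cite{BMY}.

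We show that for a typical diffeomorphism $T$ there are only the obvious changes. One may alter $T$ away from the attractor, and one may pass to iterates. For example, suppose that the support of $\mu$ is connected and that $T$ contracts volume there. Then for every smooth map $S$,
\[
S_*\mu=\mu\quad\Longrightarrow\quad S=T^k \text{ on }\supp\mu,\text{ with all derivatives, for some }k\in\mathbb Z .
\]
The measure $\mu$ records no time ordering, yet it determines the orbits on the attractor, the Lyapunov exponents and the correlation functions. No uniform or partial hyperbolicity is assumed. The word ``typical'' has a strong meaning: after an arbitrarily small random perturbation of any finite-dimensional family, the conclusion holds at \emph{every} parameter and for \emph{every} such measure.

The result is stable. If $S$ has bounded derivatives and moves $\mu$ by at most $\delta$ in the Wasserstein distance, then $S$ is within $\delta^\alpha$ of an iterate of $T$ at most points. We also prove a version in which no measure is given. For a typical connected expanding attractor, such as a solenoid or a Plykin attractor, every smooth map that sends the attractor onto itself is an iterate.

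The idea of the proof is as follows. By dissipation, most of $\mu$ lies in a set of volume $e^{-cm}$ that is defined by $m$ backward iterates. If $S$ is not an iterate, a small perturbation of $T$ moves a point $S(x)$ relative to this set. The probability that $S(x)$ stays in the set is at most $e^{-cm+O(n)}$, where $n$ is roughly the time at which the perturbation acts and $m/n$ can be taken large. This can be done independently for $N$ points $x$ in one ball of radius $e^{-n}$. On such a ball $S$ is nearly a polynomial, so there are only $e^{Hn}$ maps $S$ to consider, with $H$ independent of $N$. For large $N$ all of them are excluded at once.

The closest earlier results concern surfaces. Brown \cite{Br2} describes the smooth stabilisers of certain invariant measures of Anosov diffeomorphisms of $\mathbb T^2$. Brown and Rodriguez Hertz \cite{BRH} strengthen this and constrain the groups of surface diffeomorphisms that preserve a hyperbolic measure. These results need no typicality and allow symmetries of low regularity, so they are not contained in ours. For hyperbolic attractors, Brown \cite{Br1} constrains a second diffeomorphism for which the same set is hyperbolic, and Fisher \cite{Fi} treats diffeomorphisms that commute with $T$. Here $S$ is an arbitrary smooth map. Our theorem is a real counterpart of the results on rational maps that share a Julia set or a measure of maximal entropy \cite{LP,Ye,DFG}, and Corollary \ref{cor:disjoint} is in the spirit of Rudolph's theorem \cite{Rud}. The notion of typicality comes from prevalence \cite{HSY}. Discretising long orbits and perturbing along them goes back to Kaloshin and Hunt \cite{KH}, and perturbing many branches independently to Tsujii \cite{Ts}.

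Section \ref{sec:main} states the main result, Theorem \ref{main}. Section \ref{sec:recap} recalls some smooth ergodic theory and states five auxiliary lemmas, which are proved in the Appendix. Section \ref{sec:random} contains the probabilistic estimate, and Section \ref{sec:approx} applies it to approximate symmetries of an SRB measure. Section \ref{sec:proof} proves Theorem \ref{main} and derives its consequences for identification and linear response. Section \ref{sec:ex} gives examples and discusses the limits of the theorem.

\section{Rigidity of SRB measures and attractors}\label{sec:main}

Let $M$ be a closed connected manifold of dimension $d$, embedded in $\mathbb R^D$. Smooth means $C^\infty$. Distances are Euclidean, $\vol$ is the normalised volume of $M$, and $W_1$ is the Wasserstein distance, dual to $1$-Lipschitz functions. We write $S\equiv T$ at $x$ if two maps have the same Taylor series at $x$.

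\begin{definition}
An \emph{SRB measure} of a smooth diffeomorphism $T$ is an ergodic invariant probability measure $\mu$ that has a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds. It is \emph{dissipative} if
\[
e(T,\mu):=-\int\log|\det DT|\,d\mu>0 .
\]
An \emph{expanding attractor} is a transitive hyperbolic attractor, other than a periodic orbit, that meets its local stable manifolds in totally disconnected sets (see \cite{Wi}).
\end{definition}

A singular SRB measure without zero exponents is dissipative \cite{Ru2}. The next two assumptions are used only to obtain a single iterate on the whole support.
\begin{enumerate}
\item[(A1)] The support of $\mu$ is connected.
\item[(A2)] $\|DT^k(x)\|+\|DT^k(x)^{-1}\|\to\infty$ as $|k|\to\infty$, uniformly in $x\in\supp\mu$.
\end{enumerate}
Assumption (A2) holds if $|\det DT|<1$ on $\supp\mu$, or if $\supp\mu$ has a dominated splitting.

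We now describe the random perturbation. Fix a smooth function $\chi$ on $\mathbb R^D$ that equals $1$ for $|x|\le2$ and is supported in $|x|<3$. For each $g\ge2$ let $Q_g$ be a maximal $2^{-g}$-separated subset of $M$. Put
\begin{equation}\label{field}
Y_\omega(x)=\varepsilon_0\sum_{g\ge2}2^{-g^2}\sum_{q\in Q_g}\chi\big(2^g(x-q)\big)\sum_{|\beta|\le g}\omega_{g,q,\beta}\,(x-q)^\beta ,
\end{equation}
where $\beta$ is a multi-index and the coefficients $\omega_{g,q,\beta}$ are independent and uniform in $[-1,1]^D$. The series converges in every $C^r$ norm, uniformly in $\omega$. Let $\pi$ be the nearest-point projection onto $M$ and set $\Phi_\omega(x)=\pi(x+Y_\omega(x))$. We fix $\varepsilon_0>0$ so small that all $\Phi_\omega$ are diffeomorphisms of $M$. By decreasing $\varepsilon_0$ they can be placed in any $C^\infty$ neighbourhood of the identity.

\begin{theorem}\label{main}
Let $\{T_a\}_{a\in[0,1]^p}$, $p\ge0$, be a smooth family of diffeomorphisms of $M$. For almost every $\omega$, for every $a$, and for every SRB measure $\mu$ of $T=T_a\circ\Phi_\omega$, the following hold.
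\begin{enumerate}
\item[(I)] The critical values of any smooth map $M\to M$ form a $\mu$-null set. Every smooth hypersurface is $\mu$-null.
\item[(II)] Let $\mu$ be dissipative, $S:M\to M$ smooth, and $E$ a Borel set with $S_*(\mu|_E)\ll\mu$. Then for $\mu$-almost every $x\in E$ there is $k\in\mathbb Z$ with $S\equiv T^k$ at $x$. If $E=M$ and (A1), (A2) hold, there is a single $k$ with $S\equiv T^k$ at every point of $\supp\mu$.
\item[(III)] Let $\mu$ be dissipative. There are $r\in\mathbb N$ and $\alpha>0$ such that, for all $R,\eta>0$, there are $k_0$ and $\delta_0>0$ with the following property. If $\|S\|_{C^r}\le R$, $0<\delta\le\delta_0$ and $W_1(S_*\mu,\mu)\le\delta$, then
\[
\mu\Big\{x:\ \min_{|k|\le k_0}|Sx-T^kx|\le\delta^\alpha\Big\}\ge1-\eta .
\]
\item[(IV)] If $\mathcal A$ is a connected expanding attractor of $T$ and $S:M\to M$ is smooth with $S(\mathcal A)=\mathcal A$, then there is $k\in\mathbb Z$ with $S\equiv T^k$ at every point of $\mathcal A$.
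\end{enumerate}
\end{theorem}

We call a diffeomorphism \emph{rigid} if it satisfies (I)--(IV) for all its SRB measures. The case $p=0$ shows that rigid diffeomorphisms are $C^\infty$ dense and prevalent. Almost every perturbation of any finite-dimensional family avoids the other diffeomorphisms, and this is what we mean by infinite codimension. The proof is completed in Section \ref{sec:proof}.

\section{Recap of smooth ergodic theory}\label{sec:recap}

In this section $T$ is any smooth diffeomorphism and $\mu$ is an SRB measure of $T$. Let $\mathcal B_L(x,\varepsilon)$ be the set of $y$ with $|T^ky-T^kx|<\varepsilon$ for $0\le k<L$. We use three known facts.

\begin{proposition}\label{known}\
\begin{enumerate}
\item[(I)] For each $\eta>0$ there are a Borel set $X$ with $\mu(X)>1-\eta$, constants $C,\lambda>0$, and a family $\mathcal C$ of curves $\gamma:[0,1]\to M$, bounded in every $C^r$ norm, with the following properties. Each curve lies in the unstable manifold of a point of $\supp\mu$. For Borel sets $E\subset X$,
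\begin{equation}\label{curves}
\mu(E)\le C\sup_{\gamma\in\mathcal C}\Leb(\gamma^{-1}E).
\end{equation}
If $\gamma\in\mathcal C$, $\gamma(z)\in X$ and $j\ge0$, then
\begin{equation}\label{expand}
|(T^j\circ\gamma)'(z)|\ge C^{-1}e^{\lambda j},\qquad |(T^{-j}\circ\gamma)'(z)|\le Ce^{-\lambda j}.
\end{equation}
\item[(II)] For such a family $\mathcal C$ and each $\zeta>0$ there are $\varepsilon,C>0$ such that, for all $\gamma\in\mathcal C$, $x\in M$ and $L\ge1$,
\[
\int_{\gamma^{-1}\mathcal B_L(x,\varepsilon)}|(T^L\circ\gamma)'(z)|\,dz\le Ce^{\zeta L}.
\]
\item[(III)] The entropy $h$ of $\mu$ is positive, and for $\mu$-almost every $x$,
\[
\lim_{\varepsilon\to0}\liminf_{L\to\infty}\frac1L\log\min\{j\ge1:T^jx\in\mathcal B_L(x,\varepsilon)\}=h .
\]
\end{enumerate}
\end{proposition}

Part (I) combines the SRB property with the unstable manifold theorem \cite{Ru1,BP}. One takes for $\mathcal C$ the coordinate segments in the local unstable manifolds of a Pesin block. One obtains $X$ by discarding a small part of the block, so that the conditional densities and the Oseledets constants are bounded, and \eqref{curves} is then Fubini's theorem. Part (II) is Yomdin's theorem on local volume growth \cite{Yo}. In (III), positivity follows from the entropy formula \cite{LS}, and the limit is due to Downarowicz and Weiss \cite{DW}; see also \cite[Theorem A]{Va}.

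\subsection{Estimates for typical orbits}

Fix $\Lambda\ge e$ such that $T^{\pm1}$ are $\Lambda$-Lipschitz and $\|T^j\|_{C^2}\le\Lambda^{|j|}$ for $j\ne0$. From now on $n$ is a large integer and
\[
\rho=2^{-\lceil\sqrt n\,\rceil}.
\]
Given $\Gamma\in\mathbb N$ and $c>0$, define two sets.
\begin{itemize}
\item $\mathcal S_n$ is the set of $y$ for which at most $n$ indices $l\in[1,\Gamma n]$ admit another index $l'\in[1,\Gamma n]$ with $|T^{-l}y-T^{-l'}y|\le4\rho$.
\item $\mathcal D_n$ is the set of $y$ with $|\det DT^{-l}(y)|\ge e^{cl}$ for $n\le l\le\Gamma n$.
\end{itemize}

\begin{lemma}\label{tame}
The set of points whose $\Lambda^{-2\Gamma n}$-neighbourhood lies in $\mathcal S_n$ has $\mu$-measure tending to $1$. The same holds for $\mathcal D_n$ if $c<e(T,\mu)$.
\end{lemma}

\begin{lemma}\label{free}
Let $X,\mathcal C,\lambda$ be as in Proposition \ref{known}. There is $\sigma\in(0,1)$ such that, for large $n$, all $L\ge n$, all $\gamma\in\mathcal C$ and all sets $F\subset M$ of at most $n^2$ points,
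\[
\Leb\Big\{z\in\gamma^{-1}X:\ \#\{0\le k<L:\dist(T^k\gamma(z),F)>4\rho\}<\sigma L\Big\}\le e^{-\lambda L/4}.
\]
\end{lemma}

\begin{lemma}\label{high}
For all $\eta,\kappa,R>0$ there is $k_0$ such that, whenever $\|S\|_{C^2}\le R$,
\[
\mu\big\{x:\ |\det DS(x)|\ge\kappa\text{ and }|Sx-T^jx|<\Lambda^{-2|j|}\text{ for some }|j|>k_0\big\}\le\eta .
\]
\end{lemma}

\subsection{Two calculus estimates}

For $P:M\to M$ let $V_\kappa(P)$ be the closed $\kappa$-neighbourhood in $M$ of $P(\{|\det DP|\le\kappa\})$. The \emph{conorm} of a linear map into $T_xM$ is the radius of the largest ball about $0$ contained in the image of the unit ball.

\begin{lemma}\label{sard}
If $\|P\|_{C^2}\le R$ and $\kappa\le1$, then $\vol V_\kappa(P)\le C_R\,\kappa^{1/(2d)}$.
\end{lemma}

\begin{lemma}\label{submersion}
For each $t\in\mathbb N$ there are $C,C_*$ such that, if $f:[-1,1]^t\to M$ and $\Xi\ge\max(1,\|f\|_{C^2})$, then for every Borel set $E$,
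\[
\Leb\{\theta:\ f(\theta)\in E,\ \conorm Df(\theta)\ge\Xi^{-1}\}\le C\,\Xi^{C_*}\vol(E).
\]
\end{lemma}

We also use the following construction. Let $W$ be a submanifold of positive codimension and $w\in W$. In a chart centred at $w$ in which $W$ is a linear subspace, multiply the linear projection onto $W$ by a cutoff function, and extend the result by the constant $w$. This gives a smooth map $P:M\to M$ with $\det DP=0$ everywhere, which fixes the points of $W$ near $w$. We call it a \emph{local retraction} onto $W$.

\section{Random perturbation of finite orbits}\label{sec:random}

No invariant measure appears in this section. We fix the family $\{T_a\}$ and choose one $\Lambda$ for all the maps $T=T_a\circ\Phi_\omega$.

Fix positive integers $J,B,R$ and a rational number $c>0$. We shall choose, in this order, a constant $A$ depending on $J$, an integer $K\ge2$ depending also on $c$, and integers $r,N\ge2$ depending also on $B$. None of them depends on $R$. All statements are for $n$ large in terms of these numbers, and $C$ denotes constants independent of $n$. Put
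\[
m_s=2BK^sn\quad(s=0,1,2),\qquad \Gamma=2BK^2,\qquad \kappa=e^{-m_2}=e^{-\Gamma n}.
\]

A \emph{datum} is a tuple $(a,\gamma,S,P,L)$. Here $a\in[0,1]^p$, the curve $\gamma:[0,1]\to M$ and the maps $S,P:M\to M$ have $C^r$ norm at most $R$, and $Bn\le L\le2Bn$. Given a datum, $\omega$ and $z\in[0,1]$, put
\[
x_k=T^k\gamma(z),\qquad y_l=T^{-l}S(x_L).
\]
The \emph{path} of $z$ is the sequence $x_0,\dots,x_{L-1},y_1,\dots,y_{m_2}$. These are the points at which $\Phi_\omega$ is evaluated in the relations $x_{k+1}=Tx_k$ and $Ty_l=y_{l-1}$.

A \emph{block} is a pair $b=(g,q)$ with $q\in Q_g$ and $\sqrt n\le g\le2\sqrt n$. There are at most $e^n$ blocks. The \emph{core} and the \emph{support} of $b$ are the closed balls about $q$ of radii $2\cdot2^{-g}$ and $3\cdot2^{-g}$. Let $\theta_b=(\omega_{g,q,\beta})_{|\beta|\le J}$. This vector is uniform in a cube whose dimension does not depend on $n$, and changing it changes $T$ only on $\supp b$.

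\subsection{Moving the end of a path}

\begin{lemma}\label{move}
There is $A$, depending only on $J$, $M$ and the family, such that the following hold for every datum, every $z$ and $\omega$, every block $b$ and $s\in\{0,1\}$.
\begin{enumerate}
\item[(I)] As functions of $\theta_b$, the points $x_L$ and $y_{m_s}$ have $C^2$ norm at most $e^{Am_s}$.
\item[(II)] Suppose that $x_k\in\supp b$ for exactly one $k\in[0,L)$, and that this point is in the core. Then $\conorm(\partial x_L/\partial\theta_b)\ge e^{-Am_0}$.
\item[(III)] Suppose in addition that
\begin{itemize}
\item $y_l\in\supp b$ for at most $J$ indices $l\in[1,m_s]$, and these points are in the core;
\item $y_l\notin\supp b$ for $m_s<l\le m_{s+1}$;
\item $|\det DS(x_L)|\ge e^{-2n}$, and $|x_k-y_l|\ge\Lambda^{-5m_s}$ for $1\le l\le m_s$.
\end{itemize}
Then $\conorm(\partial y_{m_s}/\partial\theta_b)\ge e^{-Am_s}$.
\end{enumerate}
\end{lemma}

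\begin{proof}
The maps $(\theta_b,x)\mapsto(\theta_b,T^{\pm1}x)$ have uniformly bounded $C^2$ norms. We compose at most $2m_s$ of them, and $S$ at most once. This gives (I).

For (III), let $u$ be the last term of $x_0,\dots,x_{L-1},y_1,\dots,y_{m_s}$ that lies in $\supp b$. Let $u_1,\dots,u_t$ be the earlier ones, so that $0\le t\le J$. We claim that $|u-u_i|\ge\Lambda^{-5m_s}$ for each $i$. If $u_i=x_k$, this is assumed. Otherwise $u=y_l$ and $u_i=y_{l-j}$ with $0<j<l$. If the claim failed, applying $T^{-j}$ would give $|y_{l+j}-y_l|<\Lambda^{-4m_s}<2^{-g}$. Since $y_l$ is in the core, $y_{l+j}$ would be in the support. This is impossible, because $l<l+j\le2m_s\le m_{s+1}$.

Consider the polynomial
\[
\psi(x)=\prod_{i=1}^t\Big\langle x-u_i,\frac{u-u_i}{|u-u_i|}\Big\rangle .
\]
It has degree at most $J$ and bounded coefficients in powers of $x-q$. It vanishes at each $u_i$, and $\psi(u)\ge\Lambda^{-5Jm_s}$. For $v\in\mathbb R^D$ with $|v|\le1$, let a dot denote differentiation with respect to $\theta_b$ in the direction given by the coefficients of $\psi v$. Then
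\[
\dot T(x)=\varepsilon_02^{-g^2}\chi\big(2^g(x-q)\big)\,\psi(x)\,DT_a\,D\pi\,v .
\]
This vanishes at all the listed points except $u$. As $v$ varies, $\dot T(u)$ covers a ball of radius $C^{-1}2^{-4n}\Lambda^{-5Jm_s}$. We have $\dot x_0=0$ and
\[
\dot x_{j+1}=DT(x_j)\dot x_j+\dot T(x_j),\qquad \dot y_0=DS(x_L)\dot x_L,\qquad DT(y_l)\dot y_l=\dot y_{l-1}-\dot T(y_l).
\]
Hence $\pm\dot y_{m_s}$ is obtained from $\dot T(u)$ by at most $2m_s$ linear maps of conorm at least $\Lambda^{-1}$, and possibly by $DS(x_L)$, whose conorm is at least $C^{-1}e^{-2n}$. Since $n\le m_s$, this proves (III). The same calculation with $\psi=1$, stopped at $x_L$, proves (II).
\end{proof}

\subsection{Unlikely configurations}

Let $C_*$ be the exponent of Lemma \ref{submersion} for the dimension of $\theta_b$. Choose $K$ so that
\begin{equation}\label{K}
K\ge\max(2,J),\qquad cK\ge4d\log\Lambda,\qquad K\min\Big(\frac c2,\frac1{2d}\Big)\ge C_*A+2d+5 .
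\end{equation}

\begin{definition}
Given a datum and $\omega$, a point $z$ is \emph{exceptional for the block $b$} if one of the following holds.
\begin{enumerate}
\item[(E1)] For $u=x_L$ or $u=y_{m_1}$, we have $\conorm(\partial u/\partial\theta_b)\ge e^{-Am_1}$ and $u\in V_{2\kappa}(P)$.
\item[(E2)] For $s=0$ or $s=1$, we have $\conorm(\partial y_{m_s}/\partial\theta_b)\ge e^{-Am_s}$, $y_l\notin\supp b$ for $m_s<l\le m_{s+1}$, and
$|\det DT^{-(m_{s+1}-m_s)}(y_{m_s})|\ge e^{cm_{s+1}/2}$.
\end{enumerate}
A tuple $(z_1,\dots,z_N)$ is \emph{exceptional} if there are distinct blocks $b_1,\dots,b_N$ such that each $z_i$ is exceptional for $b_i$ and the path of $z_i$ avoids $\supp b_j$ for all $j\ne i$.
\end{definition}

\begin{lemma}\label{prob}
For a fixed datum, a fixed $N$-tuple is exceptional with probability at most $e^{-(2d+3)nN}$.
\end{lemma}

\begin{proof}
First fix $z$, a block $b$, and all coefficients other than $\theta_b$. By Lemmas \ref{sard}, \ref{submersion} and \ref{move}(I), the probability of (E1) is at most $Ce^{C_*Am_1-m_2/(2d)}$.

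For (E2), let $\hat T$ be the map obtained by setting $\theta_b=0$. Under (E2) it coincides with $T$ near $y_l$ for $m_s<l\le m_{s+1}$. Therefore $y_{m_s}$ belongs to
\[
\{y:\ |\det D\hat T^{-(m_{s+1}-m_s)}(y)|\ge e^{cm_{s+1}/2}\}.
\]
This set does not depend on $\theta_b$. Its volume is at most $e^{-cm_{s+1}/2}$, because the Jacobian of a diffeomorphism has integral $1$. So (E2) with a given $s$ has probability at most $Ce^{C_*Am_s-cm_{s+1}/2}$. By \eqref{K}, the point $z$ is exceptional for $b$ with probability at most $e^{-(2d+4)n}$, whatever the other coefficients are.

Now fix distinct blocks $b_1,\dots,b_N$ and all coefficients other than $\theta_{b_1},\dots,\theta_{b_N}$. Suppose that the tuple is exceptional with these blocks. Setting $\theta_{b_j}=0$ for all $j\ne i$ does not change $T$ near the path of $z_i$, so $z_i$ is still exceptional for $b_i$ after this change. This last event depends only on $\theta_{b_i}$. The $N$ events are therefore independent, and their intersection has probability at most $e^{-(2d+4)nN}$. There are at most $e^{nN}$ choices of blocks.
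\end{proof}

\subsection{Reduction to finitely many data}

Choose $r\ge10\Gamma\log\Lambda+2$. Cover $[0,1]$ by $Ce^n$ intervals of length $e^{-n}$, and cover $M$ by $Ce^{dn}$ closed balls of radius $e^{-n}$. We call these intervals and balls \emph{cells}.

\begin{proposition}\label{net}
There are $N\ge2$ and finite sets $\mathfrak D_n$ of data with the following properties.
\begin{enumerate}
\item[(I)] Given a datum $(a,\gamma,S,P,L)$ and cells $I\subset[0,1]$ and $U,U'\subset M$, there is a datum $(\tilde a,\tilde\gamma,\tilde S,\tilde P,L)\in\mathfrak D_n$ for which
\[
|a-\tilde a|,\quad\|\gamma-\tilde\gamma\|_{C^0(I)},\quad\|S-\tilde S\|_{C^1(U)},\quad\|P-\tilde P\|_{C^1(U')}
\]
are all at most $\Lambda^{-10\Gamma n}$.
\item[(II)] Almost surely, for all large $n$ and every datum in $\mathfrak D_n$, the exceptional $N$-tuples have Lebesgue measure less than $\frac12e^{-(2d+2)nN}$.
\end{enumerate}
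\end{proposition}

\begin{proof}
Fix $I,U,U'$ and $L$. Classify the data by $a$ and by the Taylor coefficients of order less than $r$ of $\gamma,S,P$ at the centres of their cells, all rounded to multiples of $e^{-rn}$. By Taylor's theorem, two data in one class differ by at most $Ce^{-(r-1)n}\le\Lambda^{-10\Gamma n}$ in the sense of (I). Put one representative of each nonempty class into $\mathfrak D_n$. For large $n$ we have $\#\mathfrak D_n\le e^{Hn}$, where the integer $H$ depends only on $r,D,p$.

Take $N=H+2$. By Lemma \ref{prob}, Fubini's theorem and Markov's inequality, the bound in (II) fails for a given datum with probability at most $2e^{-nN}$. Since $\sum_n2e^{(H-N)n}<\infty$, the Borel--Cantelli lemma applies.
\end{proof}

There are countably many choices of $(J,B,R,c)$. From now on we fix an $\omega$ for which Proposition \ref{net}(II) holds for all of them. This is the set of full probability in Theorem \ref{main}.

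\section{Approximate symmetries of an SRB measure}\label{sec:approx}

Fix any $a$, put $T=T_a\circ\Phi_\omega$, and let $\mu$ be an SRB measure of $T$. For a map $S$ define
\[
\mathcal N_n(S)=\big\{x:\ |\det DS(x)|\ge e^{-n}\ \text{ and }\ |Sx-T^jx|\ge e^{-n}\Lambda^{-2|j|}\text{ for all }j\in\mathbb Z\big\}.
\]
At these points $S$ is nondegenerate and quantitatively different from every iterate.

\begin{proposition}\label{key}
For every rational $c>0$ there are $\Gamma$ and $r$ such that, for every $R$, the $\mu$-measure of each of the following sets tends to $0$ as $n\to\infty$, uniformly in $\|S\|_{C^r}\le R$:
\begin{enumerate}
\item[(a)] $V_\kappa(S)$, where $\kappa=e^{-\Gamma n}$;
\item[(b)] $\mathcal N_n(S)\cap S^{-1}(\mathcal S_n\cap\mathcal D_n)$;
\item[(c)] $\mathcal N_n(S)$, if $\supp\mu$ is an expanding attractor and $S$ maps it into itself.
\end{enumerate}
\end{proposition}

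\begin{proof}
\emph{Step 1: constants.} Take $X,\mathcal C,\lambda$ from Proposition \ref{known} with $\mu(X)>1/2$, and $\sigma$ from Lemma \ref{free}. Choose $B$ with $\sigma B\ge4$ and $\lambda B/4\ge2d+3$. If $\supp\mu$ is an expanding attractor, choose $\lambda_0>0$ with $\|DT^{-l}|_{E^u}\|\le Ce^{-\lambda_0l}$ on it, and put
\[
C_1=(1+\log\Lambda)/\lambda_0,\qquad J=\lceil2C_1/\sigma\rceil .
\]
Otherwise put $J=1$. Section \ref{sec:random} now supplies $K,\Gamma,r,N$. They do not depend on $R$, so we may enlarge $R$ when needed.

Suppose that, for some $\eta>0$ and arbitrarily large $n$, there is a map $S$ for which one of the three sets has measure at least $\eta$. Let $E$ be its intersection with $\mathcal S_n$. By Lemma \ref{tame}, $\mu(E)\ge\eta/2$. We shall contradict Proposition \ref{net}(II).

\emph{Step 2: a datum.} The average of $1_X\circ T^{-L}$ over $Bn\le L\le2Bn$ tends to $\mu(X)$ in $L^1(\mu)$. Hence $\mu(X\cap T^{-L}E)\ge\eta/5$ for some such $L$. By \eqref{curves} there is $\gamma\in\mathcal C$ for which
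\[
Z_0=\{z:\ \gamma(z)\in X,\ x_L(z)\in E\}
\]
has measure at least $\eta/C$. We choose a map $P$, and a point $v(z)$ for each $z\in Z_0$, as follows.

In case (a), take $P=S$ and a point $v$ with $|\det DP(v)|\le\kappa$ and $|Pv-x_L|\le\kappa$. In case (b) these choices play no role, and we take $P=S$ and $v=x_L$.

In case (c), the curve $z\mapsto y_0(z)$, $z\in[0,1]$, lies in the attractor and has length at most $C\Lambda^L$. The attractor is locally the product of an unstable disc and a totally disconnected set, so this curve lies in one unstable manifold. Consequently
\begin{equation}\label{merge}
\text{the curve }z\mapsto y_l(z)\text{ has length at most }Ce^{-L}\le\rho\quad\text{for }l\ge C_1L .
\end{equation}
This applies to $l=m_1$, since $K\ge J\ge C_1$. Let $P$ be a local retraction onto the local unstable manifold of $y_{m_1}(0)$, and take $v=y_{m_1}(z)$. Then $Pv=v$ and $\det DP(v)=0$. The local unstable manifolds of a hyperbolic set have uniform size and uniform $C^r$ bounds, so $\|P\|_{C^r}$ is bounded independently of $n$.

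In each case $(a,\gamma,S,P,L)$ is a datum. By the pigeonhole principle there are cells $I,U,U'$ and a set $Z\subset Z_0\cap I$ such that $x_L\in U$ and $v\in U'$ for $z\in Z$, and
\[
\Leb Z\ge e^{-(2d+2)n}.
\]

\emph{Step 3: an isolated point on each path.} Call a tuple in $Z^N$ \emph{good} if, for each $i$, there are at least $\sigma L$ times $k<L$ at which $x_k(z_i)$ is more than $4\rho$ from the paths of all the other $z_j$. Those paths contain at most $n^2$ points. By Lemma \ref{free}, when the other $z_j$ are fixed, the condition fails for a set of $z_i$ of measure at most $e^{-\lambda L/4}\le e^{-n}\Leb Z$. So the good tuples have measure at least
\begin{equation}\label{many}
(1-Ne^{-n})(\Leb Z)^N\ge\tfrac12e^{-(2d+2)nN}.
\end{equation}

Fix a good tuple and an index $i$, and write $x_k,y_l$ for the points belonging to $z_i$. Since $x_L\in\mathcal S_n$, at most $n$ of $x_0,\dots,x_{L-1}$ are within $4\rho$ of another one. Discarding these leaves at least $\sigma L-n\ge\sigma L/2\ge2n$ of the times above. The closed balls of radius $2\rho$ about the corresponding points are disjoint. Each contains no other $x_k$ with $k<L$, and no point of another path.

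In case (b) we have $y_0\in\mathcal S_n$, so at most $n$ of these balls contain two or more of $y_1,\dots,y_{m_2}$. In case (c), \eqref{merge} shows that $y_l$ is within $\rho$ of another path when $C_1L\le l\le m_2$, so it lies in none of the balls. The balls then contain at most $C_1L$ of the $y_l$ in total.

In both cases, one of the balls contains $y_l$ for at most $J$ indices $l\in[1,m_2]$. In case (b) we choose it with at most one such index. In case (c) all these indices are at most $m_1$. In case (a) we choose any of the balls. Let $x_k$ be the centre of the chosen ball.

\emph{Step 4: passage to the finite set of data.} Take the datum in $\mathfrak D_n$ given by Proposition \ref{net}(I), and mark its objects with a tilde. It is the same datum for all tuples. Each of at most $2\Gamma n$ iterations multiplies an error by at most $\Lambda$ and adds at most $C\Lambda^{-10\Gamma n}$. Hence, for $z\in Z$,
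\begin{equation}\label{close}
|\tilde x_j-x_j|,\ |\tilde y_l-y_l|\le\Lambda^{-7\Gamma n}\qquad(0\le j\le L,\ 0\le l\le m_2).
\end{equation}
So a point of one of the new paths within $\rho$ of $\tilde x_k$ comes from a point within $2\rho$ of $x_k$.

Consider the $J+1$ disjoint annuli
\[
\{x:\ 2^{-g}<|x-\tilde x_k|\le4\cdot2^{-g}\},\qquad g=\lceil\sqrt n\,\rceil+2,\ \lceil\sqrt n\,\rceil+4,\ \dots,\ \lceil\sqrt n\,\rceil+2J+2 .
\]
They lie within $\rho$ of $\tilde x_k$. In cases (b) and (c), choose one that contains none of $\tilde y_1,\dots,\tilde y_{m_2}$. In case (a), choose the first. Take $q\in Q_g$ within $2^{-g}$ of $\tilde x_k$, and put $b_i=(g,q)$. The support of $b_i$ lies within $4\cdot2^{-g}$ of $\tilde x_k$, and its core contains all points within $2^{-g}$ of $\tilde x_k$.

Thus $\supp b_i$ meets no other new path, and the blocks $b_1,\dots,b_N$ are distinct. The hypothesis of Lemma \ref{move}(II) holds. In cases (b) and (c), every $\tilde y_l$ in the support is in the core.

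\emph{Step 5: each $z_i$ is exceptional for $b_i$.} In case (a), the choice of $v\in U'$ and \eqref{close} give $|\det D\tilde P(v)|\le2\kappa$ and $|\tilde Pv-\tilde x_L|\le2\kappa$. Together with Lemma \ref{move}(II), this is (E1).

In case (b), choose $s\in\{0,1\}$ such that $\tilde y_l\notin\supp b_i$ for $m_s<l\le m_{s+1}$. This is possible because there is at most one visit. In case (c), $s=1$ has this property. In both cases $x_L\in\mathcal N_n(S)$. Therefore $|\det D\tilde S(\tilde x_L)|\ge e^{-2n}$. For $1\le l\le m_s$ we have $|k+l-L|\le m_s$, and so
\[
|x_k-y_l|\ge\Lambda^{-l}\,|T^{k+l-L}x_L-Sx_L|\ge e^{-n}\Lambda^{-3m_s}\ge\Lambda^{-4m_s}.
\]
By \eqref{close}, $|\tilde x_k-\tilde y_l|\ge\Lambda^{-5m_s}$. Lemma \ref{move}(III) now gives $\conorm(\partial\tilde y_{m_s}/\partial\theta_{b_i})\ge e^{-Am_s}$.

In case (c), we get $\tilde y_{m_1}\in V_{2\kappa}(\tilde P)$ as in case (a), and (E1) holds. In case (b), $y_0\in\mathcal D_n$ and \eqref{K} give
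\[
|\det DT^{-(m_{s+1}-m_s)}(y_{m_s})|\ge e^{cm_{s+1}}\Lambda^{-dm_s}\ge e^{3cm_{s+1}/4}.
\]
Passing to the new datum changes the logarithm of this Jacobian by at most $Cn\Lambda^{-7\Gamma n}$, so (E2) holds.

Every good tuple is therefore exceptional for the same datum in $\mathfrak D_n$. By \eqref{many}, this contradicts Proposition \ref{net}(II).
\end{proof}

\section{Identification and linear response}\label{sec:proof}

\subsection{Proof of Theorem \ref{main}}

Apply Proposition \ref{key} with a rational $c\in(0,e(T,\mu))$ if $\mu$ is dissipative, and with $c=1$ otherwise.

\textbf{Part I.} The critical values of $S$ lie in $V_\kappa(S)$ for every $\kappa$, so they are $\mu$-null by Proposition \ref{key}(a). A hypersurface is covered by the critical values of countably many local retractions.

\textbf{Part II.} By Part I and $S_*(\mu|_E)\ll\mu$, we have $\det DS\ne0$ almost everywhere on $E$. Let $E'$ be the set of $x\in E$ such that $\det DS(x)\ne0$ and $Sx$ is not in the $T$-orbit of $x$. By Lemma \ref{high}, almost every $x\in E'$ satisfies $|Sx-T^jx|\ge\Lambda^{-2|j|}$ for all but finitely many $j$. Such a point lies in $\mathcal N_n(S)$ for all large $n$. By Lemma \ref{tame} and absolute continuity,
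\[
\mu\big(E\setminus S^{-1}(\mathcal S_n\cap\mathcal D_n)\big)\to0 .
\]
Proposition \ref{key}(b) gives $\mu(E')=0$. So for almost every $x\in E$ there is $k$ with $Sx=T^kx$.

Suppose that the $\mathbb R^D$-valued function $S-T^k$ vanishes at $x$, but not to infinite order. Then, in a chart, some partial derivative of order $\ge0$ of one of its components vanishes at $x$ and has nonzero gradient there. Such points lie in countably many smooth hypersurfaces, which are null by Part I. This proves the first assertion.

Now let $E=M$ and assume (A1), (A2). Let $E_k$ be the compact set of points of $\supp\mu$ at which $S$ and $T^k$ have the same value and the same first derivative. The sets $E_k$ are disjoint. Indeed, a point of $E_k\cap E_j$ with $k\ne j$ would be fixed by $T^{k-j}$ with derivative the identity, contrary to (A2).

Let $x\in\supp\mu$ satisfy $\det DS(x)\ne0$. Then $DS$ and its inverse are bounded on an open neighbourhood $O$ of $x$. By (A2), only finitely many $E_k$ meet $O$. Their union is closed and has full measure in $O$, so it contains $O\cap\supp\mu$. This applies to every point of every $E_k$, so each $E_k$ is open in $\supp\mu$. At least one is nonempty, and by (A1) it is all of $\supp\mu$. For this $k$ we have $S\equiv T^k$ almost everywhere, and hence on $\supp\mu$ by continuity.

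\textbf{Part III.} By Proposition \ref{key}(a) there is $\kappa_1>0$ with $\mu(V_{\kappa_1}(S))\le\eta/8$ whenever $\|S\|_{C^r}\le R$. Test $S_*\mu-\mu$ against a $\kappa_1^{-1}$-Lipschitz function with values in $[0,1]$ that equals $1$ on $S(\{|\det DS|\le\kappa_1\})$ and vanishes outside $V_{\kappa_1}(S)$. For small $\delta$ this gives
\[
\mu\{|\det DS|\le\kappa_1\}\le\eta/8+\delta/\kappa_1\le\eta/4 .
\]
Take $k_0$ from Lemma \ref{high} for $(\eta/4,\kappa_1,R)$. Let $n$ be the largest integer with $\delta\le\Lambda^{-3\Gamma n}$. By Lemma \ref{tame} and a similar test function,
\[
\mu\big(S^{-1}(\mathcal S_n\cap\mathcal D_n)\big)\ge1-o(1)-\delta\Lambda^{2\Gamma n}=1-o(1)
\]
as $\delta\to0$, uniformly in $S$. Proposition \ref{key}(b) then gives $\mu(\mathcal N_n(S))\le\eta/2$ for small $\delta$.

Thus, outside a set of measure $\eta$, we have $x\notin\mathcal N_n(S)$, although $|\det DS(x)|\ge\kappa_1\ge e^{-n}$ and $|Sx-T^jx|\ge\Lambda^{-2|j|}$ for $|j|>k_0$. At such a point $|Sx-T^kx|<e^{-n}$ for some $|k|\le k_0$. Since $\delta>\Lambda^{-6\Gamma n}$, we may take $\alpha=1/(6\Gamma\log\Lambda)$.

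\textbf{Part IV.} The attractor $\mathcal A$ is the support of an SRB measure $\mu$ \cite{Bo}, and (A1), (A2) hold. By Lemma \ref{high} and Proposition \ref{key}(c), the point $Sx$ is in the $T$-orbit of $x$ for almost every $x$ with $\det DS(x)\ne0$. By Part I and $S(\mathcal A)=\mathcal A$, some point of $\mathcal A$ is not critical for $S$. The last three paragraphs of Part II use only these facts, so they give the conclusion. \qed

\subsection{Consequences}

In this subsection $T$ is rigid and $\mu$ is a dissipative SRB measure of $T$. The first corollary singles out $T$ among its iterates.

\begin{corollary}\label{cor:ident}
Assume (A1) and (A2). Among the smooth maps $S$ that preserve $\mu$ and have $e(S,\mu)>0$, those that minimise $e(S,\mu)$ are exactly those with $S\equiv T$ on $\supp\mu$.
\end{corollary}

\begin{proof}
If $S$ preserves $\mu$, then $S\equiv T^k$ on $\supp\mu$ for some $k$, and $e(S,\mu)=k\,e(T,\mu)$.
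\end{proof}

In particular, $\mu$ determines every term $\int\xi\cdot\nabla(\varphi\circ T^k)\,d\mu$ of Ruelle's linear response series \cite{Ru3}, for every vector field $\xi$ and observable $\varphi$. Wherever that formula is valid, the optimal perturbations for an observable depend only on $\mu$ and on the constraint placed on $\xi$.

Part (III) makes the identification stable. If $S$ preserves a probability measure $\nu$, then $W_1(S_*\mu,\mu)\le(1+\operatorname{Lip}S)\,W_1(\nu,\mu)$. Suppose also that $\|S\|_{C^r}\le R$ and that $S$ is sufficiently $C^0$-close to $T$. Since $\mu$ gives no mass to periodic points, only $k=1$ can occur outside a set of small measure. So, when $W_1(\nu,\mu)$ is small,
\[
|Sx-Tx|\le C\,W_1(\nu,\mu)^\alpha\quad\text{outside a set of $\mu$-measure }2\eta .
\]

\begin{corollary}\label{cor:disjoint}
Let $S:M\to M$ be smooth and let $\nu$ be any $S$-invariant probability measure. Either $\nu$ and $\mu$ are mutually singular, or there are $j\ge1$ and $k\in\mathbb Z$ with $S^j\equiv T^k$ on a set of positive $\mu$-measure.
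\end{corollary}

\begin{proof}
If the measures are not mutually singular, they are equivalent on a set $E_0$ of positive measure. By Poincar\'e recurrence, $E=E_0\cap S^{-j}E_0$ has positive measure for some $j\ge1$. The measure $S^j_*(\mu|_E)$ is carried by $E_0$ and is absolutely continuous with respect to $\nu$, hence with respect to $\mu$. Apply Theorem \ref{main}(II) to $S^j$.
\end{proof}

\begin{corollary}\label{cor:response}
Let $\{S_\delta\}$ be a smooth family of maps with $S_0=T$, let $\dot T=\partial_\delta S_\delta|_{\delta=0}$, and let $\mu_\delta$ be any $S_\delta$-invariant probability measures.
\begin{enumerate}
\item[(I)] If $\dot T$ does not vanish identically on $\supp\mu$, then $\liminf_{\delta\to0}W_1(\mu_\delta,\mu)/|\delta|>0$.
\item[(II)] If the response $\mathcal R=\lim_{\delta\to0}(\mu_\delta-\mu)/\delta$ exists as a distribution, then $\mathcal R$ determines $\dot T$ on $\supp\mu$.
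\end{enumerate}
\end{corollary}

\begin{proof}
Let $\xi$ be a smooth vector field with $\int\xi\cdot\nabla\varphi\,d\mu=0$ for all smooth $\varphi$. Its flow $\xi^t$ preserves $\mu$. By Theorem \ref{main}(II) and Fubini's theorem, for almost every $x$ the point $\xi^t(x)$ lies in the countable $T$-orbit of $x$ for almost every $t$. This forces $\xi(x)=0$, so $\xi$ vanishes on $\supp\mu$.

Now put $\xi=\dot T\circ T^{-1}$. Invariance gives
\[
\int(\varphi-\varphi\circ S_\delta)\,d(\mu_\delta-\mu)=\int(\varphi\circ S_\delta-\varphi\circ T)\,d\mu=\delta\int\xi\cdot\nabla\varphi\,d\mu+O(\delta^2).
\]
In (I), the last integral is nonzero for some $\varphi$, while the left side is $O(W_1(\mu_\delta,\mu))$. In (II) we obtain $\mathcal R(\varphi-\varphi\circ T)=\int\xi\cdot\nabla\varphi\,d\mu$. If two perturbations have the same response, the first paragraph applies to the difference of their vector fields.
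\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Hyperbolic attractors}

The SRB measure of a transitive Anosov diffeomorphism is singular as soon as one periodic orbit has Jacobian of modulus different from $1$ \cite{Bo}. This condition is open and dense, and (A1), (A2) always hold. So, in any dimension, a rigid Anosov diffeomorphism in this set is determined on all of $M$ by its SRB measure.

A hyperbolic attractor other than $M$ has zero volume \cite{Bo}, so its SRB measure is dissipative. Part (IV) applies to the Smale--Williams solenoid and to the Plykin and DA attractors. All of these persist under perturbation.

\subsection{H\'enon-like attractors}

Area-contracting H\'enon-like families have SRB measures for Cantor sets of parameters of positive measure \cite{BY,WY}. We regard such a family as extended from a trapping disc to the sphere. A statement about a residual set of parameters would say nothing about these measures. Theorem \ref{main} has no exceptional parameters, so it covers every SRB measure of almost every perturbed family.

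\subsection{Limits of the theorem}

Some diffeomorphisms must be excluded. The SRB measure of a mixing hyperbolic attractor of $S^2$ is preserved by $S$ whenever the attractor is, and a product measure for $T_1\times T_2$ is preserved by $T_1\times\mathrm{id}$. A smooth positive invariant density is preserved by an infinite-dimensional group. Connectedness is needed for a single $k$: if $T$ exchanges two components of the attractor, one may use $T^2$ on one and the identity on the other.

The theorem does not decide whether a particular map, such as a quadratic H\'enon map, is rigid. The values of $r$ and $\alpha$ are not optimised, and the estimate in (III) omits a set of small measure. We have proved that the attractor alone determines the map only for expanding attractors.

\appendix
\section{Proofs of the auxiliary lemmas}

Put $\tau=\lfloor n^{1/4}\rfloor$. Then $\rho\Lambda^\tau\to0$ and $(\log n)/\tau\to0$.

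\begin{proof}[Proof of Lemma \ref{tame}]
Let $G_n$ be the set of $x$ with $|T^jx-x|>8\rho$ for $1\le|j|\le n^2$. For almost every $x$, Proposition \ref{known}(III) gives $\varepsilon>0$ such that the return time of $x$ to $\mathcal B_\tau(x,\varepsilon)$ exceeds $e^{h\tau/2}>n^2$ for large $n$. This Bowen ball contains the closed ball of radius $8\rho$ about $x$. The same argument applies to $T^{-1}$, since the return time formula holds for every ergodic measure. Hence $\mu(G_n)\to1$.

By invariance and Markov's inequality, outside a set of measure $\Gamma\mu(M\setminus G_n)$, at most $n$ of the points $T^{-l}y$, $1\le l\le\Gamma n$, lie outside $G_n$. Such a $y$ satisfies the definition of $\mathcal S_n$ with $8\rho$ in place of $4\rho$. Moving $y$ by $\Lambda^{-2\Gamma n}$ moves these points by at most $\Lambda^{-\Gamma n}\le\rho$. This proves the first claim.

The same move changes $\log|\det DT^{-l}(y)|$ by at most $Cn\Lambda^{-\Gamma n}$ for $l\le\Gamma n$. By Birkhoff's theorem, $l^{-1}\log|\det DT^{-l}(y)|\to e(T,\mu)>c$ almost everywhere, and the second claim follows.
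\end{proof}

\begin{proof}[Proof of Lemma \ref{free}]
Take $\varepsilon$ from Proposition \ref{known}(II) with $\zeta=\lambda/2$. By \eqref{expand},
\begin{equation}\label{bowen}
\Leb\gamma^{-1}\big(X\cap\mathcal B_L(x,\varepsilon)\big)\le Ce^{-\lambda L/2}.
\end{equation}
Partition $M$ into $C_\varepsilon$ sets of diameter less than $\varepsilon$, and choose $\sigma\in(0,1)$ with $C_\varepsilon^{\,\sigma}\le e^{\lambda/8}$. Split the times $0,\dots,L-1$ into $\lceil L/\tau\rceil$ intervals of length at most $\tau$.

Attach a record to each $z$ in the set to be estimated. If an interval contains a time at which the orbit of $\gamma(z)$ is within $4\rho$ of $F$, record one such time and a corresponding point of $F$. On the other intervals, which have total length less than $\sigma L$, record the partition element visited at each time. For large $n$ the number of records is at most
\[
(1+\tau n^2)^{\lceil L/\tau\rceil}\,C_\varepsilon^{\,\sigma L}\le e^{3\lambda L/16}.
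\]
Since $8\rho\Lambda^\tau<\varepsilon$, the points $\gamma(z)$ with a given record lie in one ball $\mathcal B_L(x,\varepsilon)$. By \eqref{bowen}, the total measure is at most $Ce^{-5\lambda L/16}\le e^{-\lambda L/4}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{high}]
Take $X,\mathcal C$ with $\mu(X)>1-\eta/2$. For $\gamma\in\mathcal C$ put $f=S\circ\gamma-T^j\circ\gamma$, so that $|f''|\le C\Lambda^{|j|}$. Let $Z$ be the set of $z$ with $\gamma(z)\in X$ and $|\det DS(\gamma(z))|\ge\kappa$. On $Z$, the quantity $|(S\circ\gamma)'|$ is bounded above and below by positive constants. By \eqref{expand} there is $\beta>0$ such that $|f'|\ge\beta$ on $Z$ whenever $|j|$ is large, uniformly in $S$ and $\gamma$.

Cut $[0,1]$ into $C\Lambda^{|j|}$ intervals on which $f'$ varies by at most $\beta/2$. On an interval that meets $Z$, the component of $f$ in some fixed direction has derivative at least $\beta/2$. So $|f|<\Lambda^{-2|j|}$ on a part of that interval of length at most $C\Lambda^{-2|j|}$. Therefore
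\[
\Leb\{z\in Z:\ |f(z)|<\Lambda^{-2|j|}\}\le C\Lambda^{-|j|}.
\]
Apply \eqref{curves}, sum over $|j|>k_0$, and take $k_0$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sard}]
Put $t=\kappa^{1/(2d)}$. Cover $\{|\det DP|\le\kappa\}$ by $Ct^{-d}$ balls of radius $t$ centred in this set. At each centre, the least singular value of $DP$ is at most $t^2$. In charts, the image of the ball therefore lies within $C_Rt^2$ of a $(d-1)$-dimensional disc of radius $C_Rt$. Since $\kappa\le t^2$, the $\kappa$-neighbourhood of this image has volume at most $C_Rt^{d+1}$. Summing over the balls gives $C_Rt$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{submersion}]
Cut the cube into $C\Xi^{2dt}$ cubes of side at most $c_0\Xi^{-2d}$, where $c_0$ is a small constant. Consider one that contains a point $\theta_0$ with $\conorm Df(\theta_0)\ge\Xi^{-1}$. By the Cauchy--Binet formula, the restriction of $Df(\theta_0)$ to some $d$ coordinates has Jacobian at least $C^{-1}\Xi^{-d}$. Its least singular value is then at least $C^{-1}\Xi^{1-2d}$. On the small cube, $Df$ varies by less than half of this number.

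So, when the remaining coordinates are fixed, $f$ is injective on the resulting $d$-dimensional cube and has Jacobian at least $C^{-1}\Xi^{-2d^2}$. By the change of variables formula and Fubini's theorem, $f^{-1}E$ has measure at most $C\Xi^{2d^2}\vol(E)$ in the small cube. Summing gives the lemma with $C_*=2dt+2d^2$.
\end{proof}

\end{document}
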